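\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\psup}[1]{{\sup_{#1}}^{+}}

\begin{document}

\title[Sharp estimates of maximal Calder\'on-Zygmund operators]
{Sharp noncommutative maximal estimates of Calder\'on-Zygmund operators under the H\"ormander condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove noncommutative maximal inequalities of weak type $(1,1)$ and strong type $(p,p)$ for truncated Calder\'on-Zygmund operators of non-convolution type whose kernels satisfy only the size condition and the classical H\"ormander conditions. The $L_p$ constant has the optimal order $p^3/(p-1)^2$. This determines the order left open by Hong, Lai, Ray and Xu, and solves Parcet's problem on the H\"ormander condition for general scalar kernels.
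\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the maximal theory of singular integrals acting on operator-valued functions. It grew out of the noncommutative Calder\'on-Zygmund (CZ) theory of Mei \cite{M} and Parcet \cite{P}. We address two basic questions about it: whether the classical H\"ormander condition is enough, and how large the $L_p$ constants are.

We begin with the hypotheses. Let $k$ be a complex function which is locally integrable off the diagonal of $\R^d\times\R^d$. A bounded operator $T$ on $L_2(\R^d)$ \emph{has kernel $k$} if
$$Tf(x)=\int_{\R^d}k(x,y)f(y)\,dy\quad\text{for a.e. }x\notin\operatorname{supp}f$$
whenever $f$ is bounded with compact support. We consider the size condition
\begin{equation}\label{size}
|k(x,y)|\le A|x-y|^{-d}
\end{equation}
and the H\"ormander conditions: for all $y,z\in\R^d$,
\begin{align}
\int_{|x-y|\ge2|y-z|}|k(x,y)-k(x,z)|\,dx&\le A,\label{H1}\\
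\int_{|x-y|\ge2|y-z|}|k(y,x)-k(z,x)|\,dx&\le A.\label{H2}
\end{align}
Every standard (Lipschitz regular) kernel satisfies all three. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Put $\N=L_\infty(\R^d)\overline\otimes\M$ and $\varphi=\int\otimes\,\tau$. We write $T$ also for $T\otimes\mathrm{id}$, and set
$$T_\eps f(x)=\int_{|x-y|>\eps}k(x,y)f(y)\,dy.$$
For $\M=\mathbb C$, conditions \eqref{size}--\eqref{H2} imply that $\sup_\eps|T_\eps f|$ is of weak type $(1,1)$ and of strong type $(p,p)$, by a theorem of Grafakos \cite{G}.

For general $\M$, Parcet proved that $T$ is of weak type $(1,1)$ when $k$ is standard, and asked whether the H\"ormander condition suffices \cite[Remark 5.5]{P}. Cadilhac, Conde-Alonso and Parcet \cite{CCP} reached an intermediate $L_2$-H\"ormander condition. Under that condition, Hong, Lai and Xu \cite{HLX} deduced the weak type $(1,1)$ of $(T_\eps)_{\eps>0}$ from an assumed maximal inequality of strong type $(p_0,p_0)$. For standard kernels, Hong, Lai, Ray and Xu \cite{HLRX} then proved the strong type $(p,p)$ with constant $O(p^4/(p-1)^3)$. They left open whether the order $(p-1)^{-2}$ of the noncommutative Doob inequality can be attained as $p\to1$ \cite[Remark 1.2]{HLRX}.

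Recently Hong, Wang, Wang and Xu \cite{HWWX} solved Parcet's problem for \emph{convolution} kernels. Their theorem on truncations again assumes a maximal strong type $(p_0,p_0)$ inequality, and they point out that they do not know how to treat general kernels. Rough homogeneous kernels, which form a different class, are studied in \cite{L,CLW,CL}.

Our main result needs neither convolution structure nor an a priori maximal inequality, and its constant is optimal in $p$.

\begin{thm}\label{main}
Let $T$ have a kernel satisfying \eqref{size}--\eqref{H2}, and let $\|T\|_{L_2\to L_2}\le A$.
\begin{itemize}
\item[(i)] For $1<p<\infty$ and $f\in L_p(\N)$,
$$\big\|\psup{\eps>0}T_\eps f\big\|_p\le C_dA\,\frac{p^3}{(p-1)^2}\,\|f\|_p.$$
The order is optimal: if $T$ is a Riesz transform (the Hilbert transform when $d=1$) and $\M=B(\ell_2)$, the best constant is at least $c_d\,p^3/(p-1)^2$.

\item[(ii)] For $f\in L_1(\N)$ and $\lambda>0$ there is a projection $e\in\N$ with
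$$\sup_{\eps>0}\|e(T_\eps f)e\|_\infty\le\lambda\quad\text{and}\quad\varphi(e^\perp)\le C_dA\,\frac{\|f\|_1}{\lambda}.$$

\item[(iii)] Suppose that $\eps_j\to0$ and that $\int_{\eps_j<|x-y|<1}k(x,y)\,dy$ converges for a.e.\ $x$. Then for $f\in L_p(\N)$ the sequence $(T_{\eps_j}f)_j$ converges bilaterally almost uniformly if $1\le p<2$, and almost uniformly if $2\le p<\infty$.
\end{itemize}
\end{thm}

\begin{remark}
As far as we know, the upper bound $(p-1)^{-2}$ is new even for the Hilbert transform. The hypothesis in (iii) is necessary, as one sees by taking $\M=\mathbb C$ and $f$ the indicator of a large ball. The convergence considered in \cite{HLRX} is bilateral for all $p$. For $p<2$, almost uniform convergence can fail already for martingales \cite{HR}.
\end{remark}

For $T$ itself, one H\"ormander condition suffices and no size condition is needed. This answers Parcet's question.

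\begin{thm}\label{weakT}
Let $T$ have a kernel satisfying \eqref{H1}, and let $\|T\|_{L_2\to L_2}\le A$. Then $T$ extends to $L_1(\N)$, and
$$\sup_{\lambda>0}\lambda\,\varphi\big(\chi_{(\lambda,\infty)}(|Tf|)\big)\le C_dA\|f\|_1.$$
\end{thm}

Here is an outline of the proofs. For the $L_1$ estimates we use the CZ decomposition of \cite{CCP}, whose bad terms are not known to be summable in $L_1$ with the right bound. We group them over the runs of scales on which a median of the kernel does not change (Lemma \ref{median}). Grouping bad terms over several scales also appears in \cite{CLW}, and, together with an expansion adapted to the kernel, in \cite{HWWX}. Medians are a familiar tool in the scalar theory; see e.g.\ \cite{Le}.

Part (i) does not follow from (ii) by interpolation, since the Marcinkiewicz theorem fails for families of non-positive maps \cite{CR}. The Cotlar inequality of \cite{HLRX} composes $T$ with a maximal operator, which costs $(p-1)^{-3}$. We rely instead on the following one-sided estimate.

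\begin{prop}\label{onesided}
Let $T$ be as in Theorem \ref{main}. For $f\in L_2(\N)$ and $\lambda>0$ there is a projection $e\in\N$ with
$$\sup_{\eps>0}\|(T_\eps f)e\|_\infty\le\lambda\quad\text{and}\quad\varphi(e^\perp)\le C_dA^2\frac{\|f\|_2^2}{\lambda^2}.$$
\end{prop}

This controls the truncations of a sum of atoms at the cost of one factor $(p-1)^{-1}$. Decomposing $f\in L_p(\N)$ into atoms costs the second factor.

\section{Preliminaries}

We write $X\lesssim Y$ if $X\le C_dY$, and $p'=p/(p-1)$. Dividing by $A$ and taking real and imaginary parts, we assume that $A=1$, that $k$ is real, and that $T(f^*)=(Tf)^*$.

\subsection{Noncommutative $L_p$-spaces}
The norm of $L_p(\M)$ is $\|x\|_p=\tau(|x|^p)^{1/p}$, where $|x|=(x^*x)^{1/2}$. For $p<\infty$ we identify $L_p(\N)$ with $L_p(\R^d;L_p(\M))$. Let $\mathcal S_\M$ be the set of elements of $\M$ whose support has finite trace.

Let $\D_n$ be the family of dyadic cubes of side $2^{-n}$. Let $\N_n$ be the algebra of functions in $\N$ that are constant on these cubes, and $\E_n$ the conditional expectation onto it. We put $f_n=\E_nf$. A \emph{step function} is a finite sum $\sum\chi_Q\otimes m_Q$ with $Q$ dyadic and $m_Q\in\mathcal S_\M$. Step functions are dense in $L_p(\N)$ for $p<\infty$.

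\subsection{Noncommutative $\ell_\infty$-valued $L_p$-spaces}
Following Pisier \cite{Pi} and Junge \cite{J}, the norm of $L_p(\N;\ell_\infty)$ is
$$\big\|\psup{n}x_n\big\|_p=\inf\Big\{\|a\|_{2p}\sup_n\|y_n\|_\infty\|b\|_{2p}:\ x_n=ay_nb\text{ for all }n\Big\}.$$
We use the following standard facts; see \cite[Section 2]{JX2} and \cite[Section 2]{HLRX}. The norm is the supremum of the norms of the finite subfamilies. For selfadjoint $x_n$ it equals $\inf\{\|a\|_p:-a\le x_n\le a\text{ for all }n\}$. These spaces form a complex interpolation scale for $1\le p\le\infty$. For finite families and $1<p<\infty$,
\begin{equation}\label{dual}
\big\|\psup{n}x_n\big\|_p\lesssim\sup\Big\{\Big|\sum_n\varphi(x_ng_n)\Big|:\ g_n\ge0,\ \Big\|\sum_ng_n\Big\|_{p'}\le1\Big\}.
\end{equation}

A family of linear maps $(A_i)$ is of \emph{weak type $(r,r)$} if for all $f\in L_r(\N)$ and $\lambda>0$ there is a projection $e$ with $\sup_i\|e(A_if)e\|_\infty\le\lambda$ and $\varphi(e^\perp)\le C\lambda^{-r}\|f\|_r^r$. It is of \emph{one-sided} weak type $(r,r)$ if the same holds with $(A_if)e$ in place of $e(A_if)e$. Both properties pass to sums of two families, by intersecting projections.

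For the operators in this paper it suffices to check these properties on step functions. Indeed, write $f=\sum_{l\ge1}f^{(l)}$ with step functions satisfying $\|f^{(l)}\|_r\lesssim4^{-l}\|f\|_r$, use the level $2^{-l}\lambda$ for $f^{(l)}$, and intersect the projections.

Let $M_tf(x)$ be the average of $f$ over the ball $B(x,t)$. By Mei's theorem \cite{M} (see also \cite{JX2}), $(M_t)_{t>0}$ is of weak type $(1,1)$, and $\|\psup{t}M_tf\|_p\lesssim(p')^2\|f\|_p$ for $1<p<\infty$.

\subsection{Almost uniform convergence}
A sequence $(x_j)$ converges \emph{almost uniformly} (a.u.) to $x$ if for each $\delta>0$ there is a projection $e$ with $\varphi(e^\perp)<\delta$ and $\|(x_j-x)e\|_\infty\to0$. Using $e(x_j-x)e$ instead defines \emph{bilateral} almost uniform (b.a.u.) convergence. The algebra of measurable operators is complete for both notions \cite[Section 2]{CLS}.

\subsection{Some auxiliary lemmas}
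For a dyadic cube $Q$, let $\widetilde Q=(4d+1)Q$. Write $x\sim_ny$ if $x\in\widetilde Q$, where $y\in Q\in\D_n$. This relation is symmetric, and it implies $x\sim_jy$ for all $j\le n$. Define
\begin{gather*}
\Lambda_nf=\sum_{Q\in\D_n}\chi_QT(\chi_{\widetilde Q}f)=\sum_{Q\in\D_n}\chi_{\widetilde Q}T(\chi_Qf),\qquad S_n=T-\Lambda_n,\\
K_m=S_m-S_{m-1}=\Lambda_{m-1}-\Lambda_m,\qquad R_n=S_n-\E_nT.
\end{gather*}
Then $S_n$ is the integral operator with kernel $k\chi_{\{x\not\sim_ny\}}$, and $K_m$ has kernel $k_m=k\chi_{\{x\sim_{m-1}y,\ x\not\sim_my\}}$. Thus $S_nf=\sum_{m\le n}K_mf$ pointwise.

For $m\le n$, the cutoff in $k_m$ is constant in each variable on the cubes of $\D_n$. Hence \eqref{H1} gives
\begin{equation}\label{dyH}
\sum_{m\le n}\int|k_m(x,y)-k_m(x,z)|\,dx\le1\qquad(y,z\in Q\in\D_n),
\end{equation}
and \eqref{H2} gives the same bound for the transposed kernels. In the next two lemmas we assume \eqref{size}--\eqref{H2}.

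\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] If $b\in L_1(\N)$ and $\E_jb=0$, then $\sum_{m\le j}\|K_mb\|_1\le\|b\|_1$.
\item[(b)] If the $h_m$ range over a finite subset of $L_2(\N)\cap\N$, then
$$\Big\|(1-\E_n)\sum_{m\le n}K_mh_m\Big\|_\infty\le\sup_m\|h_m\|_\infty.$$
\item[(c)] For $h\in L_2(\N)$ we have $\|\E_n|\Lambda_nh|^2\|_\infty\lesssim\|\E_n|h|^2\|_\infty$. The same holds for the transpose $\Lambda_n^t$.
\item[(d)] For $h\in L_2(\N)\cap\N$ we have $\|R_nh\|_\infty\lesssim\|h\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{dyH} and its transpose, by averaging in $z$. For $\xi\in\mathcal S_\M$ we have $\|T(\chi_{\widetilde Q}h)\xi\|_2\le\|\chi_{\widetilde Q}h\xi\|_2$. This gives the operator inequality $\int_Q|T(\chi_{\widetilde Q}h)|^2\le\int_{\widetilde Q}|h|^2$. The same applies to $T^t$, and (c) follows. For (d), write $R_n=(1-\E_n)S_n-\E_n\Lambda_n$ and use (b), (c) and $|\E_ng|^2\le\E_n|g|^2$.
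\end{proof}

\begin{lemma}\label{compare}
Define $n(\eps)$ by $2^{-n(\eps)}\le\eps<2^{1-n(\eps)}$. The families $(T_\eps-S_{n(\eps)})_{\eps>0}$ and $(\E_n)_{n\in\Z}$ are of weak type $(1,1)$, of strong type $(p,p)$ with constant $\lesssim(p')^2$ for $1<p<\infty$, and of one-sided weak type $(r,r)$ for $2\le r<\infty$.
\end{lemma}

\begin{proof}
Each operator $W$ in these families has a real kernel bounded by $C_dt^{-d}\chi_{\{|x-y|\le t\}}$ for some $t$. So $\pm Wf\lesssim M_tf$ for $f\ge0$, and $|Wf|^2\lesssim M_t(|f|^2)$ for all $f$. Now apply Mei's theorem, noting that $\|(Wf)e\|_\infty^2=\|e|Wf|^2e\|_\infty$.
\end{proof}

The next construction is due to Parcet \cite{P}.

\begin{lemma}\label{zeta}
Let $\pi_j\in\N_j$ be finitely many projections that are step functions. There is a projection $\zeta$ with $\varphi(\zeta^\perp)\lesssim\sum_j\varphi(\pi_j)$ such that
$$W(h\pi_j)\zeta=\zeta W(\pi_jh)=0$$
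for every step function $h$, whenever $W=\Lambda_j$ or $W=K_m$ with $m>j$.
\end{lemma}

\begin{proof}
Take $\zeta^\perp=\bigvee_j\bigvee_{Q\in\D_j}\chi_{\widetilde Q}\otimes\pi_j|_Q$. Then $\pi_j(y)\zeta(x)=0$ whenever $x\sim_jy$.
\end{proof}

\begin{lemma}\label{series}
Let $\sigma=\sum_{m\in\Z}\|x_m\|_1<\infty$ and $\lambda>0$. There is a projection $e$ with $\varphi(e^\perp)\le2\sigma/\lambda$ and $\|(\sum_{m\le n}x_m)e\|_\infty\le2\lambda$ for all $n$.
\end{lemma}

\begin{proof}
Suppose first that $x_m=0$ for $m\le m_0$, and put $s_n=\sum_{m\le n}x_m$. Set $e_{m_0}=1$ and, for $n>m_0$,
$$\pi_n=\chi_{(\lambda,\infty)}(|s_ne_{n-1}|)\le e_{n-1},\qquad e_n=e_{n-1}-\pi_n.$$
Then $|s_ne_n|=|s_ne_{n-1}|\pi_n^\perp\le\lambda$, and
$$\|s_ne_n\|_1+\lambda\varphi(\pi_n)\le\|s_ne_{n-1}\|_1\le\|s_{n-1}e_{n-1}\|_1+\|x_n\|_1.$$
So $e=\bigwedge_ne_n$ satisfies $\|s_ne\|_\infty\le\lambda$ and $\varphi(e^\perp)\le\sigma/\lambda$.

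In general, partition $\Z$ into intervals $J_0,J_1,\dots$, each bounded below, with $\sum_{m\in J_i}\|x_m\|_1\le4^{-i}\sigma$. Apply the first case to $J_i$ at level $2^{-i}\lambda$, and intersect the projections.
\end{proof}

\section{The weak type $(1,1)$ estimates}

Fix a positive step function $f=f_N$ and $\lambda>0$. Choose $n_0$ so that $f_n\le\lambda$ for $n\le n_0$. Cuculescu's projections \cite{Cu} are given by $q_n=1$ for $n\le n_0$ and
$$p_n=\chi_{(\lambda,\infty)}(q_{n-1}f_nq_{n-1}),\qquad q_n=q_{n-1}-p_n.$$
They lie in $\N_n$, and $p_n=0$ unless $n_0<n\le N$. By construction, and since $f_n\le2^df_{n-1}$,
\begin{equation}\label{cuc}
q_nf_nq_n\le\lambda,\qquad p_nf_nq_n=0,\qquad\lambda p_n\le p_nf_np_n\le2^d\lambda p_n.
\end{equation}
The decomposition of \cite{CCP} is $f=g+\sum_jb_j$, where
$$g=q_Nfq_N+\sum_jp_jf_jp_j,\qquad b_j=q_{j-1}fq_{j-1}-q_jfq_j-p_jf_jp_j.$$
It satisfies $0\le g\le2^d\lambda$, $\|g\|_1=\|f\|_1$ and $\E_jb_j=0$. Define the scalar functions
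$$\omega_j(y)=\tau\big(p_j(y)f(y)\big)+\lambda\tau\big(p_j(y)\big)\ge0.$$
By \eqref{cuc}, $\sum_j\int\omega_j\le2\sum_j\varphi(p_jf)\le2\|f\|_1$.

The next lemma says that the tails of the bad part act on scalar functions as if $\|b_j(y)\|_1$ were bounded by $\omega_j(y)$. Let $Q_j(y)$ be the cube of $\D_j$ containing $y$.

\begin{lemma}\label{median}
For every $m\in\Z$ and every locally integrable $\kappa:\R^d\to\R$,
$$\Big\|\int\kappa(y)\sum_{j\ge m}b_j(y)\,dy\Big\|_{L_1(\M)}\lesssim\sum_{j\ge m}\int\frac{\omega_j(y)}{|Q_j(y)|}\int_{Q_j(y)}|\kappa(y)-\kappa(z)|\,dz\,dy.$$
\end{lemma}

\begin{proof}
We have $\int b_j=0$, together with
$$\kappa(y)=\int_\R(\chi_{\kappa(y)>t}-\chi_{0>t})\,dt,\qquad|\kappa(y)-\kappa(z)|=\int_\R|\chi_{\kappa(y)>t}-\chi_{\kappa(z)>t}|\,dt.$$
So we may assume that $\kappa$ takes only the values $0$ and $1$.

Let $c_j=\chi_{\{\E_j\kappa>1/2\}}$ be the majority value of $\kappa$ at scale $j$, and let $G_j=\{\kappa\ne c_j\}$. For $y\in G_j$, the average of $|\kappa(y)-\kappa(z)|$ over $z\in Q_j(y)$ is at least $1/2$. Moreover $\int c_jb_j=0$. It therefore suffices to prove
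\begin{equation}\label{med1}
\Big\|\sum_{j\ge m}\int_{G_j}(\kappa-c_j)b_j\Big\|_1\lesssim\sum_{j\ge m}\int_{G_j}\omega_j.
\end{equation}

Call $Q\in\D_{t+1}$ a \emph{switching cube} if $t\ge m$ and $c_{t+1}\ne c_t$ on $Q$. For such a cube put $t(Q)=t$, and let $s(Q)$ be the least $s\ge m$ with $c_s=\dots=c_t$ on $Q$. Let
$$Q'=Q\cap G_t=\{y\in Q:\kappa(y)=c_{t+1}(y)\}.$$
Since $c_{t+1}$ is the majority value on $Q$, we have
\begin{equation}\label{half}
|Q'|\ge|Q|/2.
\end{equation}

By the Lebesgue differentiation theorem, for a.e.\ $y$ we have $c_i(y)=\kappa(y)$ for all large $i$. So for $j\ge m$ and a.e.\ $y\in G_j$ there is a first $t\ge j$ with $c_{t+1}(y)\ne c_t(y)$. Hence, up to a null set, $G_j$ is the disjoint union of the sets $Q'$ with $s(Q)\le j\le t(Q)$. On $Q'$, the functions $\kappa-c_j$ with $s(Q)\le j\le t(Q)$ all equal the same constant $\pm1$. Thus \eqref{med1} follows by summation once we show that, for each switching cube,
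\begin{equation}\label{med2}
\Big\|\int_{Q'}\sum_{j=s}^tb_j\Big\|_1\lesssim\int_{Q'}\sum_{j=s}^t\omega_j,\qquad s=s(Q),\quad t=t(Q).
\end{equation}

For $j\le t$, the functions $p_j,q_j,f_j$ are constant on the dyadic parent $\widehat Q$ of $Q$, and we identify them with their values there. Put $P=\sum_{j=s}^tp_j=q_{s-1}-q_t$ and $h=\int_{Q'}f\ge0$. The right side of \eqref{med2} equals $\tau(Ph)+\lambda|Q'|\tau(P)$. The sum on the left telescopes:
$$\int_{Q'}\sum_{j=s}^tb_j=PhP+Phq_t+q_thP-|Q'|\sum_{j=s}^tp_jf_jp_j.$$
The first term has norm $\tau(Ph)$, and the last has norm at most $2^d\lambda|Q'|\tau(P)$. By \eqref{cuc} and \eqref{half},
$$q_thq_t\le\int_{\widehat Q}q_tfq_t\le2^{d+1}\lambda|Q'|.$$
Therefore
\begin{align*}
\|q_thP\|_1=\|Phq_t\|_1&\le\|P\|_2\|Ph^{1/2}\|_2\|h^{1/2}q_t\|_\infty\\
&\lesssim\big(\lambda|Q'|\tau(P)\big)^{1/2}\tau(Ph)^{1/2}.
\end{align*}
This proves \eqref{med2}.
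\end{proof}

\begin{proof}[Proof of Theorem \ref{weakT} and Theorem \ref{main} (ii)]
It suffices to treat positive step functions. Put $x_m=K_m(\sum_{j\ge m}b_j)$. Apply Lemma \ref{median} to $\kappa=k_m(x,\cdot)$, integrate in $x$, and sum over $m$. By \eqref{dyH},
\begin{align*}
\sum_m\|x_m\|_1&\lesssim\sum_j\int\frac{\omega_j(y)}{|Q_j(y)|}\int_{Q_j(y)}\sum_{m\le j}\int|k_m(x,y)-k_m(x,z)|\,dx\,dz\,dy\\
&\le2\|f\|_1.
\end{align*}

Let $\zeta$ be given by Lemma \ref{zeta} for the projections $p_j$, so that $\varphi(\zeta^\perp)\lesssim\|f\|_1/\lambda$. Since $b_j=p_j(fq_{j-1}-f_jp_j)+q_jfp_j$, we have $\zeta(\Lambda_jb_j)\zeta=0$, and $\zeta(K_mb_j)\zeta=0$ for $m>j$. In particular $\zeta T(f-g)\zeta=\zeta(\sum_mx_m)\zeta$. As $\|Tg\|_2^2\le2^d\lambda\|f\|_1$, we obtain
$$\varphi\big(\chi_{(2\lambda,\infty)}(|Tf|)\big)\le\frac{\|Tg\|_2^2}{\lambda^2}+2\varphi(\zeta^\perp)+\frac1\lambda\sum_m\|x_m\|_1\lesssim\frac{\|f\|_1}\lambda.$$
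Of the kernel conditions only \eqref{H1} has been used, so Theorem \ref{weakT} is proved.

Now assume also \eqref{size} and \eqref{H2}. For every $n$,
$$\zeta(S_nf)\zeta=\zeta\Big(R_ng+\E_nTg+\sum_{m\le n}x_m\Big)\zeta.$$
By Lemma \ref{basic}(d), $\|R_ng\|_\infty\lesssim\lambda$. Apply Lemma \ref{compare} with $r=2$ to the second term and Lemma \ref{series} to the third, and intersect the resulting projections with $\zeta$. This shows that $(S_n)$ is of weak type $(1,1)$. By Lemma \ref{compare}, so is $(T_\eps)$.
\end{proof}

From now on \eqref{size}--\eqref{H2} are in force, so Theorem \ref{weakT} applies to both $T$ and $T^t$. Marcinkiewicz interpolation for a single operator, duality and complex interpolation give
\begin{equation}\label{Tp}
\|Tf\|_p\lesssim pp'\|f\|_p,\qquad1<p<\infty.
\end{equation}
The same bound follows for $\Lambda_n$ and $S_n$, since the cubes $\widetilde Q$, $Q\in\D_n$, have bounded overlap. The proof of Lemma \ref{basic}(d) now applies to all $h\in L_r(\N)\cap\N$ with $2\le r<\infty$.

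\section{The one-sided maximal inequalities}

We first decompose a function in $L_2$ by a variant of Cuculescu's construction in which stopped directions are restarted. Its scalar model is the stopping time argument of Pisier and Xu \cite{PX1} for L\'epingle's inequality.

\begin{lemma}\label{corona}
Let $f=f_N$ be a selfadjoint step function with $N\ge1$ and $\|f_0\|_\infty\le\lambda$. There are selfadjoint step functions $U_j$ $(j\in\Z)$ and $w_j,b_j,\beta_j,p_j,\rho_j$, the last five vanishing for $j\notin[1,N]$, with the following properties.
\begin{itemize}
\item[(a)] $p_j\in\N_j$ and $\rho_j\in\N_{j-1}$ are projections, and $\sum_j\varphi(p_j+\rho_j)\lesssim\|f\|_2^2/\lambda^2$.
\item[(b)] $\|U_j\|_\infty\le3\lambda$, $\|w_j\|_\infty\le3\lambda$, $\|U_0\|_2\le\|f\|_2$, and
$$U_j-U_{j-1}=p_j(U_j-w_j)+p_j^\perp U_jp_j.$$
\item[(c)] $\E_jb_j=0$, $\E_{j-1}\beta_j=0$, $\beta_j=\beta_j\rho_j$, and $\sum_j(\|b_j\|_1+\|\beta_j\|_1)\lesssim\|f\|_2^2/\lambda$.
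\item[(d)] For every $m\in\Z$,
$$f=U_{m-1}+\sum_{j<m}w_jp_j+\sum_{j\ge m}b_j+\sum_j\beta_j.$$
\end{itemize}
\end{lemma}

\begin{proof}
We first remove the large increments. For $1\le j\le N$ let $df_j=f_j-f_{j-1}$ and $\pi_j=\chi_{(\lambda,\infty)}(|df_j|)$. Write $df_j=\beta_j+\delta_j$, where
$$\beta_j=(1-\E_{j-1})(df_j\pi_j),\qquad\delta_j=(1-\E_{j-1})(df_j\pi_j^\perp).$$
Let $\rho_j$ be the support of $\E_{j-1}\pi_j$. On each cube of $\D_{j-1}$ it is the supremum of the $2^d$ values of $\pi_j$. Hence $\beta_j=\beta_j\rho_j$ and $\varphi(\rho_j)\le2^d\lambda^{-2}\|df_j\|_2^2$. Also
$$\|\beta_j\|_1\le2\|df_j\|_2^2/\lambda,\qquad\|\delta_j\|_\infty\le2\lambda,\qquad\|\delta_j\|_2\le\|df_j\|_2.$$

Next put $u_0=f_0$, and define by forward recursion
$$w_j=u_{j-1}+\delta_j,\qquad p_j=\chi_{(\lambda,\infty)}(|w_j|),\qquad u_j=w_jp_j^\perp.$$
These elements lie in $\N_j$, with $\|u_j\|_\infty\le\lambda$ and $\|w_j\|_\infty\le3\lambda$. By orthogonality, $\|u_j\|_2^2+\|w_jp_j\|_2^2=\|u_{j-1}\|_2^2+\|\delta_j\|_2^2$. Summing gives
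\begin{equation}\label{energy}
\|u_N\|_2^2+\sum_j\|w_jp_j\|_2^2\le\|f\|_2^2.
\end{equation}
Since $\lambda^2\varphi(p_j)\le\|w_jp_j\|_2^2$, this proves (a).

Finally put $U_j=u_N$ for $j\ge N$, and define by backward recursion
$$U_{j-1}=p_j^\perp U_jp_j^\perp+w_jp_j,\qquad b_j=U_j-p_j^\perp U_jp_j^\perp.$$
In particular $U_j=U_0$ for $j\le0$. The two summands of $U_{j-1}$ have orthogonal supports. Together with \eqref{energy}, this gives (b).

We claim that $\E_jU_j=u_j$ for $0\le j\le N$. This is clear for $j=N$. If it holds for some $j\ge1$, then $\E_jU_{j-1}=u_j+w_jp_j=w_j$, and so $\E_{j-1}U_{j-1}=u_{j-1}$. The claim gives $\E_jb_j=0$. Since $\|b_j\|_1\le6\lambda\varphi(p_j)$, (c) follows.

For (d), combine $f=U_N+\sum_jw_jp_j+\sum_j\beta_j$ with $U_j-U_{j-1}=b_j-w_jp_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{onesided}]
By Lemma \ref{compare}, it suffices to show that $(S_n)_{n\in\Z}$ is of one-sided weak type $(2,2)$. We may take $f$ to be a selfadjoint step function. After a dyadic dilation, which preserves the hypotheses on $T$, we may assume $\|f_0\|_\infty\le\lambda$.

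Apply Lemma \ref{corona}, and let $\zeta$ be given by Lemma \ref{zeta} for the projections $p_j\vee\rho_{j+1}\in\N_j$. Then $\varphi(\zeta^\perp)\lesssim\|f\|_2^2/\lambda^2$. Apply $K_m$ to Lemma \ref{corona}(d) and sum over $m\le n$. We get
\begin{equation}\label{os1}
(S_nf)\zeta=\Big(Y_n+\sum_{m\le n}x_m\Big)\zeta,
\end{equation}
where
$$Y_n=\sum_{m\le n}K_mU_{m-1},\qquad x_m=K_m\Big(\sum_{j\ge m}b_j+\sum_{j>m}\beta_j\Big).$$
By Lemma \ref{basic}(a), $\sum_m\|x_m\|_1\lesssim\|f\|_2^2/\lambda$.

To handle $Y_n$, put $v_j=U_j-U_{j-1}$. Since $K_m=\Lambda_{m-1}-\Lambda_m$, summation by parts gives
$$Z_n:=Y_n+\Lambda_nU_n=TU_0+\sum_{j\le n}\Lambda_jv_j.$$
By Lemma \ref{basic}(b) and (c), $\|(1-\E_n)Y_n\|_\infty\le3\lambda$ and $\E_n|\Lambda_nU_n|^2\lesssim\lambda^2$. Hence
\begin{equation}\label{os2}
\|Y_n-\E_nZ_n\|_\infty\lesssim\lambda,\qquad\E_n|(1-\E_n)Z_n|^2\lesssim\lambda^2.
\end{equation}

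Let $h\in L_2(\N)$ be selfadjoint. By Lemma \ref{corona}(b), the Cauchy--Schwarz inequality and Lemma \ref{basic}(c),
\begin{equation}\label{os3}
\begin{split}
|\varphi(h\Lambda_jv_j)|&\le9\lambda\|(\Lambda_j^th)p_j\|_1\le9\lambda\,\varphi(p_j)^{1/2}\varphi\big(p_j\E_j|\Lambda_j^th|^2\big)^{1/2}\\
&\lesssim\lambda\,\varphi(p_j)\|\E_j(h^2)\|_\infty^{1/2}.
\end{split}
\end{equation}
Taking the supremum over $\|h\|_\infty\le1$ gives $\|\Lambda_jv_j\|_1\lesssim\lambda\varphi(p_j)$.

Now let $H_n=TU_0+\sum_{j\le n}(1-\E_j)\Lambda_jv_j$. Then $(1-\E_n)H_n=(1-\E_n)Z_n$. Using \eqref{os3} with $h=(1-\E_j)Z_j$, and then \eqref{os2}, we find
$$\|H_j\|_2^2-\|H_{j-1}\|_2^2\le2\varphi\big(H_j(H_j-H_{j-1})\big)=2\varphi(h\Lambda_jv_j)\lesssim\lambda^2\varphi(p_j).$$
Summing over $1\le j\le N$ yields $\|H_N\|_2\lesssim\|f\|_2$.

For every $n\in\Z$ we have $\E_nZ_n=\E_nH_N+\sum_{j\le n}\E_j\Lambda_jv_j$. So \eqref{os1} becomes
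$$(S_nf)\zeta=\Big((Y_n-\E_nZ_n)+\E_nH_N+\sum_{m\le n}(x_m+\E_m\Lambda_mv_m)\Big)\zeta.$$
The first term has operator norm $\lesssim\lambda$ by \eqref{os2}. Lemma \ref{compare} with $r=2$ applies to the second. Lemma \ref{series} applies to the third, with $\sigma\lesssim\|f\|_2^2/\lambda$. Intersecting the two resulting projections with $\zeta$ completes the proof.
\end{proof}

We next turn this weak estimate into a factorization. The idea of building a maximal operator from the projections at all levels comes from \cite{JX2,CR}.

Let $(A_n)$ be either $(R_n)$ or $(\E_n)$. Both families commute with the involution, are uniformly bounded for the operator norm, and are of one-sided weak type $(2,2)$. Given $f\in L_r(\N)$ with $2\le r<\infty$, split off $f\chi_{(\lambda,\infty)}(|f|)$ and apply the weak estimate to it and to its adjoint. This produces a projection $e(\lambda)$ with
\begin{equation}\label{split}
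\begin{gathered}
\sup_n\big(\|(A_nf)e(\lambda)\|_\infty+\|e(\lambda)A_nf\|_\infty\big)\lesssim\lambda,\\
\varphi\big(e(\lambda)^\perp\big)\lesssim\lambda^{-2}\varphi\big(|f|^2\chi_{(\lambda,\infty)}(|f|)\big)\le\lambda^{-r}\|f\|_r^r.
\end{gathered}
\end{equation}
By \eqref{Tp} and Lemma \ref{compare}, it follows that
\begin{equation}\label{osr}
(T_\eps)_{\eps>0}\text{ is of one-sided weak type }(r,r)\text{ for }2\le r<\infty.
\end{equation}

\begin{lemma}\label{factor}
Let $2<r\le4$, $0<\theta\le1/2$ and $f\in L_r(\N)$. There are $h\in L_r(\N)_+$ and $y_n\in\N$ such that
$$A_nf=h^{1-\theta}y_nh^\theta,\qquad\|h\|_r\lesssim(r-2)^{-1/2}\|f\|_r,\qquad\|y_n\|_\infty\lesssim\theta^{-1/2}.$$
\end{lemma}

\begin{proof}
For $i\in\Z$ let $e_i=\bigwedge_{l\ge i}e(2^l)$ and $\pi_i=e_i-e_{i-1}$. Put $h=\sum_i2^i\pi_i$. By \eqref{split}, $\varphi(e_i^\perp)\lesssim4^{-i}\varphi(|f|^2\chi_{(2^i,\infty)}(|f|))$. Therefore
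$$\|h\|_r^r\le\sum_i2^{ir}\varphi(e_{i-1}^\perp)\lesssim\varphi\Big(|f|^2\sum_i2^{i(r-2)}\chi_{(2^i,\infty)}(|f|)\Big)\lesssim\frac{\|f\|_r^r}{r-2},$$
which implies the bound for $h$.

Fix $n$ and write $X=A_nf$. Then $\|\pi_iX\|_\infty+\|X\pi_i\|_\infty\lesssim2^i$. The projection $1-\sum_i\pi_i=\bigwedge_ie_i$ annihilates $X$ on both sides. Define
$$y'=\sum_i2^{-i}\pi_iX\sum_{l\ge i}2^{\theta(i-l)}\pi_l,\qquad y''=\sum_l\Big(\sum_{i>l}2^{(1-\theta)(l-i)}\pi_i\Big)2^{-l}X\pi_l.$$
The summands of $y'$ have orthogonal left supports, so
$$(y')^*y'\lesssim\sum_i\sum_{l\ge i}4^{\theta(i-l)}\pi_l\lesssim\theta^{-1}.$$
Similarly $y''(y'')^*\lesssim(1-\theta)^{-1}$. These bounds also show that both series converge weakly.

Put $y_n=y'+y''$. Then $2^{i(1-\theta)+l\theta}\pi_iy_n\pi_l=\pi_iX\pi_l$ for all $i,l$. That is, $h^{1-\theta}y_nh^\theta=X$.
\end{proof}

\section{Proof of Theorem \ref{main}}

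Part (ii) was proved in Section 3. For (i), fix a finite set $F\subset\Z$; all suprema over $n$ below are taken over $F$. Let $B_p$ be the least constant $\ge1$ such that
$$\big\|\psup{n}S_nf\big\|_p\le B_p\|f\|_p$$
for every semifinite $\M$ and every $f\in L_p(\N)$. It is finite by \eqref{Tp}, and we must bound it independently of $F$. In the next three lemmas,
$$1<p\le\frac32\qquad\text{and}\qquad\frac1s=\frac1p-\frac12.$$

\begin{lemma}\label{product}
For $a\in L_2(\N)$ and $b\in L_s(\N)$,
$$\big\|\psup{n}(S_na)b\big\|_p\lesssim p'B_p^{1/p'}\|a\|_2\|b\|_s.$$
\end{lemma}

\begin{proof}
Let $(g_n)$ be as in \eqref{dual}, and put $D=(\sum_ng_n)^{1/2}$. Then $\|D\|_{2p'}\le1$, and $g_n=Du_nD$ with $u_n\ge0$ and $\sum_nu_n\le1$. Consider the bilinear form
$$\Phi(a,c)=\sum_n\varphi\big(D(S_na)\,c\,u_n\big).$$
We have $\sum_n\varphi((S_na)bg_n)=\Phi(a,bD)$ and $\|bD\|_{2p}\le\|b\|_s$. So it suffices to bound $\Phi$ on $L_2\times L_{2p}$.

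For $\alpha,\beta\in L_2(\N)$ and contractions $y_n$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\sum_n\varphi(\alpha y_n\beta u_n)\Big|\le\sum_n\|u_n^{1/2}\alpha\|_2\|\beta u_n^{1/2}\|_2\le\|\alpha\|_2\|\beta\|_2.
\end{equation}
Factoring $(S_na)$ in $L_p(\N;\ell_\infty)$ and using H\"older's inequality, we obtain
\begin{equation}\label{end1}
|\Phi(a,c)|\le B_p\|a\|_p\|c\|_{2p'}.
\end{equation}

Next let $\theta=1/(2p'-1)$ and $r=2+2\theta$, so that
$$\frac1r=\frac12-\frac1{4p'},\qquad\frac1{2p'}+\frac{1-\theta}r=\frac12,\qquad\frac\theta r+\frac1r=\frac12.$$
Write $S_na=R_na+\E_n(Ta)$, where $\|Ta\|_r\lesssim\|a\|_r$ by \eqref{Tp}. Apply Lemma \ref{factor} to each of the two terms. Then \eqref{CS}, with $\alpha=Dh^{1-\theta}$ and $\beta=h^\theta c$, yields
\begin{equation}\label{end0}
|\Phi(a,c)|\lesssim\theta^{-1/2}(r-2)^{-1/2}\|a\|_r\|c\|_r\lesssim p'\|a\|_r\|c\|_r.
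\end{equation}

Finally, $\eta=1/(2p'-3)$ satisfies $0<\eta\le1/p'$ and
$$\frac{1-\eta}r+\frac\eta p=\frac12,\qquad\frac{1-\eta}r+\frac\eta{2p'}=\frac1{2p}.$$
Bilinear complex interpolation between \eqref{end0} and \eqref{end1} gives
$$|\Phi(a,c)|\lesssim(p')^{1-\eta}B_p^\eta\|a\|_2\|c\|_{2p}.\qedhere$$
\end{proof}

We refine the dyadic filtration by bisecting one coordinate at a time. This gives partitions $\mathcal B_j$ with $\mathcal B_{dn}=\D_n$, in which each member of $\mathcal B_{j-1}$ is the union of two congruent members of $\mathcal B_j$. We call their members \emph{boxes}.

An \emph{atomic sum} is a finite sum $\sum_Ia_Ib_I$ over distinct boxes, where $a_I\in L_2(\N)$ is supported in $I$, $\int a_I=0$, and $b_I\in L_s(\M)$. For such a sum we put
$$\|a\|_2=\Big(\sum_I\|a_I\|_2^2\Big)^{1/2},\qquad\|b\|_s=\Big\|\Big(\sum_I\chi_I|b_I|^2\Big)^{1/2}\Big\|_s.$$

\begin{lemma}\label{atoms}
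Every atomic sum satisfies
$$\Big\|\psup{n}S_n\Big(\sum_Ia_Ib_I\Big)\Big\|_p\lesssim\big(p'B_p^{1/p'}+B_{3/2}\big)\|a\|_2\|b\|_s.$$
\end{lemma}

\begin{proof}
Regard $a=(a_I)_I$ as a row and $b=(\chi_Ib_I)_I$ as a column in a matrix algebra over $\N$. Their norms there are $\|a\|_2$ and $\|b\|_s$, and $ab=\sum_Ia_Ib_I$. We have
$$S_n(ab)=(S_na)b+\Gamma_n(b),\qquad\Gamma_n(b)=\sum_I\chi_{I^c}(S_na_I)b_I.$$
Lemma \ref{product} handles $(S_na)b$. Keeping $a$ fixed, we prove that
\begin{equation}\label{tail}
\big\|\psup{n}\Gamma_n(b)\big\|_p\lesssim B_{3/2}\|a\|_2\|b\|_s.
\end{equation}

For $(p,s)=(3/2,6)$, this follows from $\|ab\|_{3/2}\le\|a\|_2\|b\|_6$ and Lemma \ref{product}.

We check that \eqref{tail} also holds for $(p,s)=(1,2)$. Let $2^{-j}$ be the longest side of $I$, and put $\psi(y)=\|a_I(y)b_I\|_{L_1(\M)}$. Then $\|\psi\|_2\le\|a_I\|_2\|b_I\|_2$. Since $\E_j(a_Ib_I)=0$, Lemma \ref{basic}(a) gives
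$$\sum_{m\le j}\|K_m(a_Ib_I)\|_1\le|I|^{1/2}\|\psi\|_2.$$
For $m>j$, \eqref{size} gives $\int_{I^c}|k_m(x,y)|\,dx\lesssim1$. This integral vanishes unless $\operatorname{dist}(y,I^c)\lesssim2^{-m}$, and such $y\in I$ form a set of measure $\lesssim2^{j-m}|I|$. Hence
$$\|\chi_{I^c}K_m(a_Ib_I)\|_1\lesssim2^{(j-m)/2}|I|^{1/2}\|\psi\|_2.$$
By the triangle inequality in $L_1(\N;\ell_\infty)$,
\begin{align*}
\big\|\psup{n}\Gamma_n(b)\big\|_1&\le\sum_{I,m}\|\chi_{I^c}K_m(a_Ib_I)\|_1\\
&\lesssim\sum_I\|a_I\|_2|I|^{1/2}\|b_I\|_2\le\|a\|_2\|b\|_2.
\end{align*}

To interpolate, let $(\beta_I)$ be an arbitrary column in $L_s(\N)$ and put $b_I=|I|^{-1}\int_I\beta_I$. The noncommutative Stein inequality \cite{PX2} states that
$$\Big\|\Big(\sum_j|\mathbb E_jz_j|^2\Big)^{1/2}\Big\|_s\le C_s\Big\|\Big(\sum_j|z_j|^2\Big)^{1/2}\Big\|_s,\qquad1<s<\infty,$$
for the conditional expectations $\mathbb E_j$ of any filtration. Apply it to $(\mathcal B_j)$ and $z_j=\sum_{I\in\mathcal B_j}\chi_I\beta_I$. It gives $\|b\|_s\lesssim\|(\sum_I|\beta_I|^2)^{1/2}\|_s$ for $s=2$ and $s=6$. So the linear map $(\beta_I)\mapsto(\Gamma_n(b))_n$ has norm $\lesssim B_{3/2}\|a\|_2$ at both endpoints. Complex interpolation and the choice $\beta_I=\chi_Ib_I$ prove \eqref{tail}.
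\end{proof}

The next lemma is a form of the algebraic atomic decomposition; see \cite{HJP} and the references there. We include the proof to keep track of the constant. Let $\N'=L_\infty(\Omega)\overline\otimes q\M q$, where $\Omega$ is a finite union of members of $\mathcal B_{j_0}$ and $q$ is a projection of finite trace.

\begin{lemma}\label{algebraic}
Let $(\xi_j)_{j_0<j\le J}\subset\N'$ be martingale differences for $(\mathcal B_j)$. Let $\delta>0$, and put $G_j=(\delta+\sum_{i\le j}|\xi_i|^2)^{1/2}\in\N'$. Then $\sum_j\xi_j$ is an atomic sum with $\|a\|_2\|b\|_s\le\sqrt2\,\|G_J\|_p$.
\end{lemma}

\begin{proof}
The function $\xi_j$ takes opposite values on the two halves of each member of $\mathcal B_{j-1}$. So $G_j$ is $\mathcal B_{j-1}$-measurable. Put $\sigma_{j_0}=0$ and $\sigma_j=G_j^{2-p}$ for $j>j_0$. This sequence increases, because $t\mapsto t^{1-p/2}$ is operator monotone. Define
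$$b_j=(\sigma_j-\sigma_{j-1})^{1/2},\qquad a_j=\sum_{i\ge j}\xi_i\sigma_i^{-1}b_j.$$
Then $\sum_ja_jb_j=\sum_i\xi_i$. For $I\in\mathcal B_{j-1}$ take $a_I=\chi_Ia_j$ and $b_I=b_j|_I$. The summands of $a_j$ are martingale differences, so $\int a_I=0$. By their orthogonality,
$$\|a\|_2^2=\sum_i\varphi(|\xi_i|^2\sigma_i^{-1})=\sum_i\varphi\big((G_i^2-G_{i-1}^2)G_i^{p-2}\big)\le\frac2p\sum_i\varphi(G_i^p-G_{i-1}^p).$$
The last step is the tangent inequality at $G_i^2$ for the concave functional $x\mapsto\varphi(x^{p/2})$. Thus $\|a\|_2^2\le2\|G_J\|_p^p$. Finally, $\|b\|_s=\|\sigma_J^{1/2}\|_s=\|G_J\|_p^{1-p/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i): the upper bound]
Let $1<p\le3/2$. For a step function $f$ we have $\|\E_nf\|_p\to0$ as $n\to-\infty$. So the step functions with $\E_nf=0$ for some $n$ are dense in $L_p(\N)$. Each of them is a finite sum of martingale differences in an algebra $\N'$ as above.

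We use Randrianantoanina's optimal form \cite{R} of the noncommutative Burkholder--Gundy inequality of \cite{PX2}. It gives martingale differences $\xi_j,\xi_j'\in L_p(\N')$ with $f=\sum_j\xi_j+\sum_j(\xi_j')^*$ and
$$\Big\|\Big(\sum_j|\xi_j|^2\Big)^{1/2}\Big\|_p+\Big\|\Big(\sum_j|\xi_j'|^2\Big)^{1/2}\Big\|_p\le\frac C{p-1}\|f\|_p,$$
where $C$ is absolute. Lemmas \ref{atoms} and \ref{algebraic}, with $\delta\to0$, show that
$$\Big\|\psup{n}S_n\Big(\sum_j\xi_j\Big)\Big\|_p\lesssim\big(p'B_p^{1/p'}+B_{3/2}\big)\Big\|\Big(\sum_j|\xi_j|^2\Big)^{1/2}\Big\|_p.$$
This holds first for bounded $\xi_j$, and then in general by continuity. The maximal norm is invariant under adjoints, so the same bound applies to the second sum. Therefore
\begin{equation}\label{boot}
B_p\lesssim(p')^2B_p^{1/p'}+p'B_{3/2},\qquad1<p\le3/2.
\end{equation}

Lemma \ref{factor} with $r=4$ and $\theta=1/2$ shows that $(R_n)$ is of strong type $(4,4)$. Interpolating with Lemma \ref{basic}(d) gives $\|\psup{n}R_nf\|_p\lesssim\|f\|_p$ for all $4\le p<\infty$. Since $S_n=R_n+\E_nT$, Lemma \ref{compare} and \eqref{Tp} yield
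$$B_p\lesssim p,\qquad4\le p<\infty.$$

By interpolation, $B_{3/2}\le B_{4/3}^{5/6}B_4^{1/6}\lesssim B_{4/3}^{5/6}$. Thus \eqref{boot} at $p=4/3$ gives $B_{4/3}\lesssim B_{4/3}^{1/4}+B_{4/3}^{5/6}$. As $B_{4/3}$ is finite, we get $B_{4/3}\lesssim1$, and hence $B_p\lesssim1$ for $4/3\le p\le4$.

For $1<p\le4/3$, \eqref{boot} now reads $B_p\lesssim(p')^2B_p^{1/p'}$. So $B_p\lesssim(p')^{2p}\lesssim(p')^2$, because $(p')^{p-1}$ is bounded in this range.

We have shown that $B_p\lesssim p^3/(p-1)^2$ for all $1<p<\infty$, uniformly in $F$. Taking the supremum over $F$ and applying Lemma \ref{compare} gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i): optimality]
Let $T$ be the first Riesz transform with its usual normalization, and let $C_p$ be the best constant for $\M=B(\ell_2)$. For $p\ge2$ we have $C_p\ge\|T\|_{L_p(\R^d)\to L_p(\R^d)}\gtrsim p$, by the classical theory. For $p<2$ we transfer the triangular truncation example that Junge and Xu \cite{JX1} used for Doob's inequality.

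The operator $T_\eps$ is a Fourier multiplier with symbol $\mu(\eps\xi)$. Here $\mu$ is bounded and vanishes at infinity, and $\mu(\xi)+i\xi_1/|\xi|\to0$ as $\xi\to0$. For $1\le n\le N$, let $v_n\in\mathbb C^N$ be the sum of the first $n$ basis vectors. Let $\chi=\chi_{[0,1]^d}$ and, for $\rho>1$,
$$V(x)=\operatorname{diag}\big(e^{i\rho^jx_1}\big)_{j=1}^N,\qquad f=\chi\,Vv_Nv_N^*V,\qquad\eps_n=\rho^{-n-1/2}.$$
Then $\|f\|_p=N$, and the $(j,l)$ entry of $f$ is $\chi e^{i(\rho^j+\rho^l)x_1}$. As $\rho\to\infty$, the number $\eps_n(\rho^j+\rho^l)$ tends to $0$ if $j,l\le n$, and to $\infty$ otherwise. By Plancherel's theorem and dominated convergence,
$$V^*(T_{\eps_n}f)V^*\longrightarrow-i\chi\,v_nv_n^*$$
in $L_2$, and hence in $L_p$ on the unit cube.

Multiplication by fixed contractions on either side does not increase the maximal norm. Thus $\|\psup{n\le N}\chi\,v_nv_n^*\|_p\le C_pN$. Averaging a majorant over the cube, we find an $N\times N$ matrix $a\ge0$ with $v_nv_n^*\le a$ for all $n$ and $\|a\|_p\le2C_pN$.

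We can write $v_n=a^{1/2}w_n$ with $|w_n|\le1$. So the triangular matrix $\Delta$ with columns $v_1,\dots,v_N$ satisfies $\|\Delta\|_1\le(N\operatorname{tr}a)^{1/2}$. The singular values of $\Delta$ are $\big(2\sin\frac{(2j-1)\pi}{4N+2}\big)^{-1}$, $1\le j\le N$, so $\|\Delta\|_1\gtrsim N\log N$. Consequently
$$N\log^2N\lesssim\operatorname{tr}a\le N^{1/p'}\|a\|_p\le2C_pN^{1+1/p'}.$$
Choosing $N=\lceil e^{p'}\rceil$ gives $C_p\gtrsim(p')^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Let $\phi\in C_c^\infty(\R^d)$. By \eqref{size}, $k(x,y)(\phi(y)-\phi(x))$ is integrable in $y$ near $x$. So the hypothesis implies that $T_{\eps_j}\phi$ converges a.e. The differences $T_{\eps_j}\phi-T_{\eps_l}\phi$ are supported in a fixed compact set.

Now let $g\in C_c^\infty(\R^d)\otimes\mathcal S_\M$, and choose a projection $q\in\M$ of finite trace with $g=gq$. By Egorov's theorem there are sets $G$ of arbitrarily small measure such that $e'=1-\chi_G\otimes q$ satisfies
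\begin{equation}\label{egorov}
\|(T_{\eps_j}g-T_{\eps_l}g)e'\|_\infty\to0\qquad(j,l\to\infty).
\end{equation}

Let $2\le p<\infty$, $f\in L_p(\N)$ and $\delta>0$. By density and \eqref{osr}, for each $i\ge1$ there are $g_i\in C_c^\infty(\R^d)\otimes\mathcal S_\M$ and a projection $e_i$ with
$$\varphi(e_i^\perp)<2^{-i}\delta,\qquad\sup_{\eps>0}\|(T_\eps(f-g_i))e_i\|_\infty\le1/i.$$
Choose $e_i'$ as in \eqref{egorov} for $g_i$, with $\varphi(1-e_i')<2^{-i}\delta$. Put $e=\bigwedge_i(e_i\wedge e_i')$. Then $\varphi(e^\perp)<2\delta$, and for every $i$,
$$\limsup_{j,l\to\infty}\|(T_{\eps_j}f-T_{\eps_l}f)e\|_\infty\le2/i.$$
So $(T_{\eps_j}f)$ is a.u.\ Cauchy, and it converges a.u.

For $1\le p<2$, parts (i) and (ii) show that $(T_\eps)$ is of weak type $(p,p)$. The same argument, with the projections on both sides, gives b.a.u.\ convergence.
\end{proof}

\end{document}
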